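\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathtools}
\usepackage[colorlinks]{hyperref}
\usepackage[left=3cm,top=3cm,right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cl}{cl}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
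\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\bs}{\mathbf{s}}

\numberwithin{equation}{section}

\subjclass[2020]{14C25, 14H40, 14G17, 14T20}

\begin{document}

\title[Tautological cycles in every characteristic]{Frameworks, local monodromy, and tautological cycles on Jacobians in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, in every characteristic, the $s$-th Beauville component of the generic curve of genus $g$ is nonzero modulo algebraic equivalence once $g\geq s^{\log_2 s+O(1)}$. For $s\geq 2$, nonvanishing was known only in characteristic zero, through Hodge theory. More generally, the tautological ring of the generic Jacobian is a polynomial ring in a range that grows with $g$. This proves the stable form of Polishchuk's conjecture over any field. We also find such cycles over fields whose transcendence degree exceeds by only one the least value allowed by the Bloch--Beilinson conjectures.
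\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Background}
Let $C$ be a smooth projective curve of genus $g$, embedded in its Jacobian $J$. Write $A_\bullet(J)$ for the group of geometric cycles on $J$ with rational coefficients, modulo algebraic equivalence. The class of the curve splits under the multiplication maps $[n]$ into its \emph{Beauville components} (\cite{Be86}):
\[
[C]=\sum_{s\geq 0}C_{(s)}\,,\qquad [n]_*C_{(s)}=n^{s+2}C_{(s)}\,.
\]
Under the Pontryagin product $\star$, these classes generate the \emph{tautological ring} of $J$ (\cite{Be04}). Many relations are known. Colombo and van Geemen \cite{CvG} showed that $C_{(s)}=0$ if $C$ has gonality at most $s+1$. Polishchuk \cite{Pol} found relations that hold for all curves of genus $g$, and conjectured that the generic curve satisfies no others.

Nonvanishing is harder to prove. Ceresa \cite{Cer} showed that $C_{(1)}\neq0$ for a very general complex curve of genus $g\geq3$. Fakhruddin \cite{Fak} extended this to every characteristic, and proved over $\bC$ that $C_{(2)}\neq 0$ for $g\geq 11$. For arbitrary $s$ one has the following result of Voisin \cite{Voi}, which uses a family of plane curves studied by Ikeda \cite{Ike}.

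\begin{theorem*}[Voisin]
Let $C$ be a very general complex curve of genus $g>s(s+3)/2$. Then $C_{(s)}\neq 0$ in $A_1(J)$.
\end{theorem*}

The results for $s\geq 2$ rest on infinitesimal variations of Hodge structure. These arguments do not apply in characteristic $p$, where differential forms are killed by $p$ and by inseparable base change. To our knowledge, it was open whether a single curve in positive characteristic has $C_{(s)}\neq0$ for some $s\geq2$.

\subsection{Our contribution}
We settle this question for all $s$ and all $p$, and we treat products of the $C_{(s)}$ at the same time. Put
\[
\gamma(0)=1\,,\qquad \gamma(1)=3\,,\qquad \gamma(s)=5\,(2s+2)^{1+\lceil\log_2 s\rceil}\quad (s\geq 2)\,.
\]
For a nonempty multiset $\bs=\{s_1,\dots,s_m\}$ of nonnegative integers, put
\[
C_{\bs}\coloneqq C_{(s_1)}\star\dots\star C_{(s_m)}\in A_m(J)\,,\qquad |\bs|\coloneqq\sum_i s_i\,,\qquad \gamma(\bs)\coloneqq\sum_i\gamma(s_i)\,.
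\]
We call $C_\bs$ a \emph{monomial} of dimension $m$ and level $|\bs|$.

\begin{maintheorem}[=Theorem~\ref{thm:generic}]\label{ThmA}
Let $k$ be any field and let $C$ be the geometric generic curve of genus $g$ over $k$. If $\gamma(\bs)\leq g$, then $C_\bs$ is not a linear combination of the monomials $C_{\bs'}$ with $\bs'\neq\bs$. In particular, $C_{(s)}\neq0$ in $A_1(J)$ for $g\geq\gamma(s)$.
\end{maintheorem}

Thus the monomials of dimension $m$ and level $r$ satisfy no relation at all when $g\geq m\gamma(r)$. Polishchuk's conjecture therefore holds in each fixed bidegree for all large $g$, in every characteristic.

We deduce Theorem~\ref{ThmA} from a statement about curves with few moduli, which appears to be new in characteristic zero as well.

\begin{maintheorem}[=Theorem~\ref{thm:main}]\label{ThmB}
Let $k_0$ be $\bQ$ or $\bF_p(t)$. Let $g\geq\gamma(\bs)$ and $r=|\bs|$. There is a smooth projective curve $C$ of genus $g$ over a finite extension of $k_0(t_1,\dots,t_r)$ such that $C_\bs$ is not a linear combination of the other monomials in $A_\bullet(J)$.
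\end{maintheorem}

The Bloch--Beilinson conjectures predict that all classes of level $r$ vanish over fields of transcendence degree less than $r-1$ over $k_0$. So the number of parameters in Theorem~\ref{ThmB} should be at most one more than optimal.

\begin{maintheorem}[=Corollary~\ref{cor:applications}]\label{ThmC}
Let $C$ be the geometric generic curve of genus $g$ over any field.
\begin{itemize}
\item[(i)] If $n\geq 3$ and $g\geq\gamma(n-2)$, then the modified diagonal of $C^n$ has infinite order modulo algebraic equivalence.
\item[(ii)] If $g\geq 3m$, then the $m$-th Pontryagin power of the Ceresa cycle has infinite order modulo algebraic equivalence.
\item[(iii)] If $s\geq2$ and $g\geq\gamma(s)$, then $C_{(s)}$ is a nonzero element of the rational Griffiths group of $J$, represented by a cycle with zero $\ell$-adic Abel--Jacobi invariant.
\end{itemize}
\end{maintheorem}

Our genus bounds are not expected to be sharp. Over $\bC$, Voisin's bound for a single component is better than ours, and she conjectures that $g\geq 2s+1$ suffices. We prove neither that conjecture nor Polishchuk's conjecture outside the stated range.

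The proof takes place over a henselian field $L$ whose cohomology is an exterior algebra. There the class of an algebraically trivial cycle lies in the ideal generated by $H^1(L)$. This is an $\ell$-adic form of a principle due to Nori \cite{Nor} and Voisin \cite{Voi} in Hodge theory. It remains to find a class on $J$ that is killed by $H^1(L)$ and has nonzero integral over $C$. For a totally degenerate curve this is a condition on the dual graph, and we meet it by solving a problem in statics.

The evaluation of Abel--Jacobi classes on tori of commuting Dehn twists goes back to Church and Farb \cite{CF}. For $s=1$, graph-theoretic obstructions were developed by Zharkov \cite{Zha}, by Corey, Ellenberg and Li \cite{CEL}, and by Shnidman and Sweeting \cite{SS}. Our graph for $s=1$ is Zharkov's graph $K_4$.

\subsection{Structure of the paper}
In \S\ref{sec:prelim} we compare degenerating curves with surface bundles over real tori. In \S\ref{sec:obstruction} we give the obstruction to algebraic equivalence. In \S\ref{sec:frameworks} we define frameworks and attach cohomology classes to them. In \S\ref{sec:construction} we construct frameworks of every level. In \S\ref{sec:proofs} we prove Theorems~\ref{ThmB} and~\ref{ThmA}, and in \S\ref{sec:consequences} we deduce Theorem~\ref{ThmC}.

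\subsection*{Notations and conventions}
\begin{itemize}
\item[(i)] We fix distinct primes $p$ and $\ell$. When $k_0=\bQ$, the choice of $p$ is arbitrary. Cohomology has coefficients in $\bQ_\ell$ unless indicated. Our base rings contain all $\ell$-power roots of unity, and we omit Tate twists.
\item[(ii)] For a variety $X$ over a field $L$, we write $\overline X$ for its base change to an algebraic closure. Thus $H^\bullet(X)$ is absolute cohomology, a module over $H^\bullet(L)$, and $H^\bullet(\overline X)$ is geometric cohomology. The group $A_\bullet(X)$ always refers to cycles on $\overline X$.
\item[(iii)] Graphs are finite, and loops and multiple edges are allowed. Each edge $e$ is oriented, from $e^-$ to $e^+$. The \emph{genus} of a connected graph is its first Betti number. A \emph{flow} is a $1$-cycle, that is, a function on the edges with zero net outflow at each vertex.
\end{itemize}

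\section{Preliminaries on degenerating curves}\label{sec:prelim}

\subsection{Admissible fields}

\begin{definition}
An \emph{admissible field of rank $r$} is a field $L$ that is henselian for a real valuation, whose residue field is $\overline{\bF}_p$, and whose value group has a subgroup of finite index isomorphic to $\bZ[1/\ell]\oplus\bZ^r$. We write $\cO_L$ for its valuation ring.
\end{definition}

By ramification theory (\cite[Chapter 5]{EP}), the absolute Galois group $\Gal_L$ is an extension of $\bZ_\ell^r$ by a profinite group of order prime to $\ell$. Hence
\[
H^\bullet(L)=\textstyle\bigwedge^\bullet H^1(L)\,,\qquad \dim H^1(L)=r\,.
\]
A finite extension $L'$ of $L$ is again admissible of rank $r$, and restriction identifies $H^\bullet(L)$ with $H^\bullet(L')$. Varieties over $L$ have finite cohomology with $\bZ/\ell^n$ coefficients, so the Hochschild--Serre spectral sequence passes to $\bQ_\ell$ coefficients.

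\subsection{Local monodromy}\label{subsec:monodromy}
Let $C_0$ be a stable $n$-pointed curve of genus $g$ over $\overline{\bF}_p$, with dual graph $G=(V,E)$. The stack $\Mbar_{g,n}$ is smooth and proper over $\bZ$, and its boundary is a relative normal crossing divisor (\cite{Knu}). Let $S$ be its strict henselization at $C_0$. For $e\in E$, let $q_e\in\cO(S)$ be an equation of the locus where the node $e$ persists. Let $U\subset S$ be the complement of these divisors, and let $f\colon\cC\to U$ be the universal curve.

This family has a topological model $f\colon\cC^{\mathrm{top}}\to(\bR/\bZ)^E$, obtained by plumbing. For each vertex $v$ take a compact oriented surface $\Sigma_v$. It has the genus and the marked points of the corresponding normalized component of $C_0$, and one boundary circle for each half-edge at $v$. For each edge take an annulus $\Sigma_e=[0,1]\times\bR/\bZ$ with angular coordinate $\varphi$. Over the point $(\tau_e)_{e\in E}$, glue the two ends of $\Sigma_e$ to $\Sigma_{e^-}$ and $\Sigma_{e^+}$ by
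\begin{equation}\label{eq:gluing}
\varphi=\varphi^-\,,\qquad \varphi=\varphi^++\tau_e\,,
\end{equation}
where $\varphi^\pm$ is a fixed angular coordinate on the relevant boundary circle of $\Sigma_{e^\pm}$. We write $\Sigma$ for the fiber over $0$. The monodromy along the $e$-th circle is the Dehn twist in $\Sigma_e$.

The following comparison is standard.

\begin{lemma}\label{lem:comparison}
The Kummer classes of the $q_e$ identify the maximal pro-$\ell$ quotient of $\pi_1(U)$ with $\bZ_\ell^E$. Moreover:
\begin{itemize}
\item[(i)] The action of $\pi_1(U)$ on $H^1$ of a geometric fiber, with any of its marked points removed, factors through $\bZ_\ell^E$ and is given by the Dehn twists.
\item[(ii)] For every unipotent $\bQ_\ell$-representation $W$ of $\bZ_\ell^E$ there are isomorphisms
\[
H^\bullet(U,W)\cong H^\bullet(\bZ_\ell^E,W)\cong H^\bullet((\bR/\bZ)^E,W)\,,\quad
H^\bullet(\cC,W)\cong H^\bullet(\cC^{\mathrm{top}},W)\,.
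\]
They are compatible with cup products, with $f_*$, and with restriction to fibers and to marked sections.
\end{itemize}
\end{lemma}

\begin{proof}
The generic points of the divisors $q_e=0$ have characteristic zero. Abhyankar's lemma (\cite[XIII, \S5]{SGA1}) therefore gives $\pi_1(U)=\prod_{\ell'\neq p}\bZ_{\ell'}^E$. The intersection of these divisors is flat over $\bZ$, so it has a complex point. Let $U_\bC\to U$ be the analogue of $U$ formed in $\Mbar_{g,n,\bC}$ at that point. In a small analytic neighborhood of the point, the family of smooth curves is homotopy equivalent to $\cC^{\mathrm{top}}\to(\bR/\bZ)^E$. Since $\pi_1(U_\bC)\to\pi_1(U)$ is surjective and Dehn twists are unipotent, we get (i).

By relative purity, $H^\bullet(U,\bZ/\ell)$ is the exterior algebra on the classes of the $q_e$ (\cite[XVI]{SGA4}). The same holds for $U_\bC$, for $\bZ_\ell^E$ and for $(\bR/\bZ)^E$. D\'evissage and passage to the limit give the first two isomorphisms of (ii). Each $R^if_*\bQ_\ell\otimes W$ is unipotent. So the last isomorphism follows from proper base change, the comparison theorem over $\bC$, and the Leray spectral sequence. All maps involved are pullbacks, which gives the compatibilities.
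\end{proof}

\subsection{From surface bundles to algebraic curves}\label{subsec:transfer}
Let $G$ be a connected graph of genus $g\geq1$ with a base vertex $o$. Choose a stable curve $C_0$ with dual graph $G$, in which every component is rational and carries three marked points. We use one marked point on the component $o$ as a base point.

Let $\Theta$ be a $\bQ$-vector space of dimension $r$, and let $\lambda\colon E\to\Theta$ be any function. Choose a lattice $\bZ^r\subset\Theta$ containing the values of $\lambda$, and put $\bT=\Hom(\bZ^r,\bR/\bZ)$. We view elements of $\Theta$ as constant $1$-forms on $\bT$, so that $H^\bullet(\bT,\bQ)=\bigwedge^\bullet\Theta$. The function $\lambda$ defines a map $\bT\to(\bR/\bZ)^E$. Pulling back $\cC^{\mathrm{top}}$ gives a surface bundle with a section,
\[
f\colon M=M(G,\lambda)\longrightarrow\bT\,.
\]

In any family with connected fibers and a section, an invariant class $a$ in $H^1$ of the fiber has a unique lift to the total space that vanishes on the section. We call it the \emph{normalized lift} and denote it by $\tilde a$.

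\begin{proposition}\label{prop:transfer}
Let $k_0$ be $\bQ$ or $\bF_p(t)$. There exist an admissible field $L$ of rank $r$, algebraic over $k_0(t_1,\dots,t_r)$, and a smooth projective pointed curve $f\colon C\to\Spec L$ of genus $g$, together with identifications
\[
H^\bullet(L)=H^\bullet(\bT)\,,\qquad H^\bullet(L,H^1(\overline C))=H^\bullet(\bT,H^1(\Sigma))
\]
of algebras and of modules, with the following property. For all invariant classes $a_1,\dots,a_n\in H^1(\Sigma)$, the class $f_*(\tilde a_1\cdots\tilde a_n)$ is the same whether it is computed on $C$ or on $M$.
\end{proposition}

\begin{proof}
Let $\varpi=p$ if $k_0=\bQ$, and $\varpi=t$ otherwise. Extend the $\varpi$-adic valuation to $K=k_0(t_1,\dots,t_r)$ so that the values of $\varpi,t_1,\dots,t_r$ are linearly independent over $\bQ$. Take the values of the $t_j$ so small that every monomial $\varpi\, t^{\lambda(e)}$ has positive value. Here $t^{\lambda}=t_1^{\lambda_1}\cdots t_r^{\lambda_r}$. Let $L$ be obtained from the strict henselization of $K$ by adjoining a compatible system of roots $\varpi^{1/\ell^i}$. Then $L$ is admissible, and the Kummer classes of $t_1,\dots,t_r$ identify the maximal pro-$\ell$ quotient of $\Gal_L$ with $\bZ_\ell^r$.

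Complete the $q_e$ to a system of \'etale coordinates on $\Mbar_{g,3|V|}$ over $\bZ$. Since $\cO_L$ is strictly henselian, there is a local morphism $\Spec\cO_L\to S$ with $q_e\mapsto\varpi\, t^{\lambda(e)}$. Let $C$ be the generic fiber of the resulting curve. The Kummer class of $\varpi$ vanishes over $L$. So $\Gal_L\to\bZ_\ell^E$ factors through the map $\bZ_\ell^r\to\bZ_\ell^E$ given by $\lambda$, which is the completion of $\pi_1(\bT)\to\bZ^E$. This gives the two identifications. They are compatible with pullback from $H^\bullet(U,W)\cong H^\bullet((\bR/\bZ)^E,W)$, and so are their analogues for any unipotent $W$.

Put $H=H^1(\Sigma)$. Let $\xi\in H^1(\cC,H^\vee)$ be the normalized lift of the identity in $H\otimes H^\vee$, and let
\[
\kappa=f_*(\xi^{\otimes n})\in H^{n-2}(U,(H^\vee)^{\otimes n})\,.
\]
By Lemma~\ref{lem:comparison}, the class $\kappa$ corresponds to the class defined in the same way from $\cC^{\mathrm{top}}$. Over both $L$ and $\bT$, the lift $\tilde a_i$ is the contraction of $\xi$ with $a_i$. So in both cases $f_*(\tilde a_1\cdots\tilde a_n)$ is the contraction of the pullback of $\kappa$ with $a_1\otimes\dots\otimes a_n$.
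\end{proof}

\section{An obstruction to algebraic equivalence}\label{sec:obstruction}

Throughout this section, $L$ is an admissible field.

\subsection{Algebraically trivial cycles}
Let $X$ be a smooth projective variety over $L$. Let $Z$ be an $m$-cycle on $\overline X$, defined over a finite extension $L'$. For $\omega\in H^n(X)$, let
\[
\langle Z,\omega\rangle\in H^{n-2m}(L')=H^{n-2m}(L)
\]
be the pushforward of $\cl(Z)\cdot\omega$ along $X_{L'}\to\Spec L'$. It does not depend on $L'$.

\begin{proposition}\label{prop:obstruction}
Suppose that $\theta\cdot\omega=0$ for all $\theta\in H^1(L)$. Then $Z\mapsto\langle Z,\omega\rangle$ factors through $A_m(X)$.
\end{proposition}

\begin{proof}
Modulo rational equivalence, the algebraically trivial cycles are spanned by cycles $Z=\Gamma_*([b]-[a])$. Here $a\neq b$ are points of a smooth projective curve $T$ of positive genus, and $\Gamma$ is a correspondence from $T$ to $X$. The hypothesis on $\omega$ is preserved by finite extensions of $L$. We may therefore assume that all these data are defined over $L$. Since the moduli stack is proper, we may also assume that $(T,a,b)$ extends to a stable curve over $\cO_L$. The map $\Gamma_*$ is $H^\bullet(L)$-linear, so it suffices to prove
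\begin{equation}\label{eq:decomposable}
\cl([b]-[a])\in H^1(L)\cdot H^1(T)\,.
\end{equation}

The class $\cl([b]-[a])$ vanishes in $H^2(\overline T)$. Its image in $H^1(L,H^1(\overline T))$ is, up to sign, the class of the extension
\[
0\longrightarrow H^1(\overline T)\longrightarrow H^1(\overline T\smallsetminus\{a,b\})\longrightarrow\bQ_\ell\longrightarrow0
\]
(\cite[\S9]{Jan}). This class is represented by the cocycle $\sigma\mapsto(\sigma-1)y$, where $y$ lifts $1$.

As $\cO_L$ is strictly henselian, the stable model is pulled back from a base $S$ as in \S\ref{subsec:monodromy}. By Lemma~\ref{lem:comparison}(i), the group $\Gal_L$ acts on the middle term through $\ell$-adic powers of Dehn twists along disjoint curves. The Picard--Lefschetz formula then gives $(\sigma'-1)(\sigma-1)=0$ for all $\sigma,\sigma'\in\Gal_L$. So the cocycle takes invariant values, and is therefore a homomorphism. In other words, it equals $\sum_j\theta_j\otimes y_j$ with $\theta_j\in H^1(L)$ and invariant classes $y_j\in H^1(\overline T)$.

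It follows that $\cl([b]-[a])$ differs from $\pm\sum_j\theta_j\cdot\tilde y_j$ by an element of the last step of the Hochschild--Serre filtration. That step is the image of $H^2(L)=H^1(L)\cdot H^1(L)$. This proves \eqref{eq:decomposable}.
\end{proof}

\subsection{Pairing with monomials}\label{subsec:pairing}
Let $C$ be a pointed curve over $L$, embedded in its Jacobian $J$ by means of the base point. We identify $H^1(\overline J)$ with $H^1(\overline C)$. An invariant class $a$ has a normalized lift $\tilde a\in H^1(J)$, and this restricts to the normalized lift on $C$. Given invariant classes $(a_i)_{i\in I}$ indexed by a finite ordered set, put $\omega_{I'}=\prod_{i\in I'}\tilde a_i$ for $I'\subseteq I$.

\begin{lemma}\label{lem:pontryagin}
For all $s_1,\dots,s_m\geq0$ we have
\[
\langle C_{(s_1)}\star\dots\star C_{(s_m)},\,\omega_I\rangle=\sum_{\substack{I=I_1\sqcup\dots\sqcup I_m\\ |I_j|=s_j+2}}\pm\,\langle C,\omega_{I_1}\rangle\cdots\langle C,\omega_{I_m}\rangle\,,
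\]
where the sign is that of the permutation taking $I$ to $(I_1,\dots,I_m)$.
\end{lemma}

\begin{proof}
Consider the map $J^m\to J$ given by $(x_j)\mapsto\sum_jn_jx_j$. By uniqueness of normalized lifts, it pulls $\tilde a$ back to $\sum_jn_j\operatorname{pr}_j^*\tilde a$. Integrating over $C^m$ gives
\[
\langle[n_1]_*C\star\dots\star[n_m]_*C,\,\omega_I\rangle=\sum_{I=I_1\sqcup\dots\sqcup I_m}\pm\prod_{j=1}^m n_j^{|I_j|}\langle C,\omega_{I_j}\rangle\,.
\]
The Beauville decomposition holds modulo rational equivalence over any field (\cite{DM}), so $[n]_*C=\sum_sn^{s+2}C_{(s)}$. Now compare the coefficients of $\prod_jn_j^{s_j+2}$.
\end{proof}

\section{Frameworks}\label{sec:frameworks}

\subsection{Definition and first examples}
Let $G=(V,E)$ be a graph and let $\Theta$ be a $\bQ$-vector space. Fix functions $\lambda\colon E\to\Theta$ and $\alpha\colon E\to\bQ$. We say that a flow $u\colon E\to\bQ$ has \emph{period} $\theta\in\Theta$, with \emph{potential} $X\colon V\to\Theta$, if
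\begin{equation}\label{eq:potential}
X(e^+)-X(e^-)=u(e)\lambda(e)-\alpha(e)\theta\qquad\text{for all }e\in E\,.
\end{equation}
One may think of $\lambda(e)$ as a formal edge length and of $u(e)$ as a slope.

\begin{definition}\label{def:framework}
A \emph{framework of level $s$} consists of data $(G,\Theta,\lambda,\alpha)$ as above, with $G$ connected and $\dim\Theta=s$, together with flows $u_0,\dots,u_s$ of period $0$ and potentials $X_0,\dots,X_s$ for them, such that:
\begin{itemize}
\item[(a)] every $\theta\in\Theta$ is the period of some flow;
\item[(b)] the element
\[
D\coloneqq\sum_{e\in E}\alpha(e)\sum_{i=0}^s(-1)^iu_i(e)\bigwedge_{j\neq i}X_j(e^-)\ \in\ \textstyle\bigwedge^s\Theta
\]
is nonzero.
\end{itemize}
\end{definition}

\begin{example}\label{ex:low}
A single loop with $\alpha=u_0=1$ is a framework of level $0$ and genus $1$.

For level $1$, let $\Theta=\bQ\theta$ and let $G$ be the complete graph on the four corners of the unit square. Orient the sides counterclockwise. On a side, put
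\[
\lambda=\theta\,,\qquad\alpha=1\,,\qquad(u_0,u_1)=e^+-e^-\,.
\]
On a diagonal, put $\lambda=-\theta$, $\alpha=0$ and $(u_0,u_1)=e^--e^+$. Then $u_0$ and $u_1$ are flows of period $0$, whose potentials are $\theta$ times the two coordinate functions. The unit flow around the square has period $\theta$, with potential $0$. Finally, $D=-2\theta$. This is a framework of level $1$ and genus $3$.
\end{example}

\subsection{Differential forms attached to flows}\label{subsec:forms}
Let $G$ be connected, and let $M=M(G,\lambda)\to\bT$ be the surface bundle of \S\ref{subsec:transfer}. It is the union of the pieces $\Sigma_v\times\bT$ and $\Sigma_e\times\bT$. Fix a smooth function $\rho$ on $[0,1]$ that equals $0$ near $0$ and $1$ near $1$, and regard it as a function on each annulus.

Let $\tilde\alpha$ be the $1$-form that equals $\alpha(e)\,d\rho$ on $\Sigma_e\times\bT$ and vanishes elsewhere. It is closed and it vanishes on the section.

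Let $u$ be a flow of period $\theta$ with potential $X$. Since $u$ is a flow, each $\Sigma_v$ carries a closed $1$-form $\eta_v$ that equals $u(e)\,d\varphi^\pm$ near the boundary circle belonging to $e$. After adding an exact form, we may assume that its integrals between the origins of the boundary circles are rational. Define
\begin{equation}\label{eq:eta}
\eta=\begin{cases}\eta_v+X(v)&\text{on }\Sigma_v\times\bT\,,\\ u(e)\,d\varphi+X(e^-)-\rho\,\alpha(e)\,\theta&\text{on }\Sigma_e\times\bT\,.\end{cases}
\end{equation}
The two formulas agree at the tail end of $\Sigma_e$. At the head end, \eqref{eq:gluing} gives $d\varphi=d\varphi^++\lambda(e)$, so they agree by \eqref{eq:potential}. Thus $\eta$ is a global $1$-form on $M$, and
\begin{equation}\label{eq:deta}
d\eta=\theta\wedge\tilde\alpha\,.
\end{equation}
If $\theta=0$, then $\eta$ is closed and has rational periods. It vanishes on the section if $X(o)=0$.

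Let $\eta_0,\dots,\eta_k$ come from flows $u_0,\dots,u_k$ of period $0$. As $\tilde\alpha$ is supported on the annuli, integration along the fiber gives
\begin{equation}\label{eq:integral}
f_*(\tilde\alpha\wedge\eta_0\wedge\dots\wedge\eta_k)=\pm\sum_{e\in E}\alpha(e)\sum_{i=0}^k(-1)^iu_i(e)\bigwedge_{j\neq i}X_j(e^-)\,.
\end{equation}

\begin{lemma}\label{lem:moments}
In a framework of level $s$, the element $D$ does not change if constants are added to the $X_i$. Moreover, the sum \eqref{eq:integral} formed from any proper subset of $\{u_0,\dots,u_s\}$ is zero.
\end{lemma}

\begin{proof}
By Definition~\ref{def:framework}(a) and \eqref{eq:deta}, the class of $\tilde\alpha$ in $H^\bullet(M,\bQ)$ is killed by $\Theta$. Adding a constant to $X_i$ adds an element of $\Theta$ to $\eta_i$, so the first claim follows from \eqref{eq:integral}. For a proper subset, the projection formula shows that \eqref{eq:integral} is an element of $\bigwedge^k\Theta$, with $k<s$, that is killed by $\Theta$. Such an element is zero.
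\end{proof}

\section{Frameworks of every level}\label{sec:construction}

This section is devoted to the following existence statement.

\begin{theorem}\label{thm:frameworks}
For every $s\geq0$ there is a framework of level $s$ and genus at most $\gamma(s)$.
\end{theorem}

By Example~\ref{ex:low} we may assume that $s\geq2$. Let $\Theta$ have basis $\theta_1,\dots,\theta_s$, and let $N$ be a $\bQ$-vector space with basis $z,x_1,\dots,x_s,y_1,\dots,y_s$. The vertices of our graph will be points of $\Theta\otimes N$.

\subsection{Resolving loads by bars}
A \emph{bar} consists of two points $P^-,P^+\in\Theta\otimes N$ and elements $\lambda\in\Theta$, $u\in N$ with
\[
P^+-P^-=\lambda\otimes u\,.
\]
Its \emph{load} is $u\otimes([P^-]-[P^+])\in N\otimes\bQ[\Theta\otimes N]$, where $\bQ[\,\cdot\,]$ denotes the space of finite formal linear combinations of points. A translate of a bar is a bar.

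For $1\leq k\leq s$ consider the plane $\Pi_k=\theta_k\otimes(\bQ x_k+\bQ y_k)$. For a nonempty subset $I\subseteq\{1,\dots,s\}$, put $\Pi_I=\bigoplus_{k\in I}\Pi_k$. Let $\mathcal F_I$ be the space of functions on $\Pi_I$ spanned by the products $\prod_{k\in I}F_k$, with $F_k$ an affine function on $\Pi_k$. We call $\mu=\sum_ic_i[P_i]\in\bQ[\Pi_I]$ \emph{balanced} if $\sum_ic_iF(P_i)=0$ for all $F\in\mathcal F_I$.

For $|I|=1$, the next lemma is a case of the classical fact that a system of forces in equilibrium can be resolved by a truss (see \cite{CW}).

\begin{lemma}\label{lem:truss}
Let $\mu\in\bQ[\Pi_I]$ be balanced and supported on at most $n$ points. Then $z\otimes\mu$ is the sum of the loads of at most $(3n+3)\,n^{\lceil\log_2|I|\rceil}$ bars.
\end{lemma}

\begin{proof}
Write $\mu=\sum_ic_i[P_i]$. We use induction on $|I|$.

\emph{One plane.} Let $I=\{k\}$ and $P_i=\theta_k\otimes p_i$. For $w,w'\in N$ and $c\in\bQ$, let $B(w,w',c)$ be the bar from $\theta_k\otimes w$ to $\theta_k\otimes w'$ with $u=c(w'-w)$ and $\lambda=\theta_k/c$. If $c=0$, this bar is omitted. Choose affinely independent points $a_1,a_2,a_3$ of $\bQ x_k+\bQ y_k$, with barycentric coordinates $\beta_1,\beta_2,\beta_3$. Put
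\[
m_{jj'}=\sum_ic_i\,\beta_j(p_i)\,\beta_{j'}(p_i)=m_{j'j}\,.
\]
Take the bars
\[
B(p_i,\ a_j+z,\ c_i\beta_j(p_i))\quad\text{and}\quad B(a_j+z,\ a_{j'}+z,\ -m_{jj'})\quad(j<j')\,.
\]
There are at most $3n+3$ of them. Their total load at $P_i$ is
\[
c_i\sum_j\beta_j(p_i)(a_j+z-p_i)=c_iz\,.
\]
Their total load at $\theta_k\otimes(a_j+z)$ is
\[
-\sum_ic_i\beta_j(p_i)(a_j+z-p_i)+\sum_{j'}m_{jj'}(a_j-a_{j'})\,.
\]
This vanishes, because $\sum_ic_i\beta_j(p_i)=0$ and $a_j-p_i=\sum_{j'}\beta_{j'}(p_i)(a_j-a_{j'})$.

\emph{Several planes.} Split $I=I'\sqcup I''$ into nonempty parts of size at most $\lceil|I|/2\rceil$, and write $P_i=P_i'+P_i''$ accordingly. Let $\epsilon_i'\in\mathcal F_{I'}^\vee$ and $\epsilon_i''\in\mathcal F_{I''}^\vee$ be the evaluations at $P_i'$ and $P_i''$. Since $\mu$ is balanced,
\begin{equation}\label{eq:tensor}
\sum_ic_i\,\epsilon_i'\otimes\epsilon_i''=0\,.
\end{equation}
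Choose a set $R$ of indices such that $(\epsilon_j')_{j\in R}$ is a basis for the span of all the $\epsilon_i'$. For $i\notin R$ write $\epsilon_i'=\sum_{j\in R}b_{ij}\epsilon_j'$. Define
\begin{align*}
\mu_i'&=c_i[P_i']-\sum_{j\in R}c_ib_{ij}[P_j']\ \in\bQ[\Pi_{I'}]&&(i\notin R)\,,\\
\mu_j''&=c_j[P_j'']+\sum_{i\notin R}c_ib_{ij}[P_i'']\ \in\bQ[\Pi_{I''}]&&(j\in R)\,.
\end{align*}
Each $\mu_i'$ is balanced by the choice of the $b_{ij}$. Each $\mu_j''$ is balanced by \eqref{eq:tensor} and the independence of the $\epsilon_j'$ for $j\in R$. There are at most $n$ of these elements in all, and each is supported on at most $n$ points.

Translate $\mu_i'$ by $P_i''$ and $\mu_j''$ by $P_j'$, and add the results. The terms $c_ib_{ij}[P_j'+P_i'']$ cancel, and the sum is $\mu$. Since $\lceil\log_2\lceil|I|/2\rceil\rceil=\lceil\log_2|I|\rceil-1$, the induction hypothesis gives the stated bound.
\end{proof}

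\subsection{Proof of Theorem~\ref{thm:frameworks}}
Put
\[
P=\sum_{k=1}^s\theta_k\otimes x_k\,,\qquad Q=\sum_{k=1}^s\theta_k\otimes y_k\,,\qquad c_i=(-1)^{s-i}\binom si\,,
\]
and consider
\[
\mu=\sum_{i=0}^sc_i\bigl([iP]-[iP+Q]\bigr)\,.
\]
If $h$ is a polynomial of degree at most $s$, then $\sum_ic_ih(i)$ is $s!$ times its coefficient of degree $s$. For $F=\prod_{k=1}^sF_k$ with $F_k$ affine, $F(iP)$ and $F(iP+Q)$ are polynomials in $i$ of degree at most $s$, with the same coefficient of $i^s$. Hence $\mu$ is balanced. By Lemma~\ref{lem:truss} with $n=2s+2$, the element $z\otimes\mu$ is the total load of at most $(6s+9)(2s+2)^{\lceil\log_2s\rceil}$ bars.

Form a graph whose vertices are the endpoints of these bars and the points $iP$ and $iP+Q$. Each bar is an edge, with its given $\lambda$ and $u$, and with $\alpha=0$. For $0\leq i\leq s$, add an edge $e_i$ from $iP+Q$ to $iP$ with
\[
\lambda(e_i)=0\,,\qquad u(e_i)=c_iz\,,\qquad\alpha(e_i)=1\,.
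\]
The net outflow along the new edges is $-z\otimes\mu$, so $u$ is an $N$-valued flow. Every edge satisfies
\[
e^+-e^-=\lambda(e)\otimes u(e)-\alpha(e)Q\quad\text{in }\Theta\otimes N\,.
\]
Take coordinates in $N$ and compare with \eqref{eq:potential}. The $y_k$-coordinate of $u$ is a flow of period $\theta_k$. By linearity, condition (a) of Definition~\ref{def:framework} holds. The coordinates of $u$ along $z,x_1,\dots,x_s$ are flows $u_0,\dots,u_s$ of period $0$. Their potentials are the corresponding coordinates of the vertices. Only the edges $e_i$ contribute to $D$, and on them only $u_0$ is nonzero. Thus
\[
D=\sum_{i=0}^sc_i\,(i\theta_1)\wedge\dots\wedge(i\theta_s)=s!\;\theta_1\wedge\dots\wedge\theta_s\neq0\,.
\]

The graph may be disconnected. However, condition (a) passes to each connected component, and $D$ is the sum of the contributions of the components. So some component is a framework of level $s$. Its genus is at most the total number of edges, which is at most
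\[
(6s+9)(2s+2)^{\lceil\log_2s\rceil}+s+1\leq\gamma(s)\,.
\]
This proves the theorem. \qed

\section{Independence of tautological classes}\label{sec:proofs}

\begin{theorem}\label{thm:main}
Let $k_0$ be $\bQ$ or $\bF_p(t)$. Let $\bs=\{s_1,\dots,s_m\}$, let $g\geq\gamma(\bs)$, and put $r=|\bs|$. There is a smooth projective curve $C$ of genus $g$ over a finite extension of $k_0(t_1,\dots,t_r)$ such that $C_\bs$ is not a linear combination of the other monomials in $A_\bullet(J)$.
\end{theorem}

\begin{proof}
\emph{The curve.} For each $i$, Theorem~\ref{thm:frameworks} gives a framework $(G_i,\Theta_i,\lambda_i,\alpha_i)$ of level $s_i$ and genus at most $\gamma(s_i)$. Let $D_i\in\bigwedge^{s_i}\Theta_i$ be its invariant from Definition~\ref{def:framework}(b). Choose one vertex in each $G_i$, and identify these vertices to a single vertex $o$. Add loops at $o$ to obtain a graph $G$ of genus $g$. Put $\Theta=\bigoplus_i\Theta_i$. Let $\lambda$ equal $\lambda_i$ on $G_i$ and $0$ on the added loops. Proposition~\ref{prop:transfer} gives an admissible field $L$ and a curve $C$ over $L$. As $L$ is algebraic over $k_0(t_1,\dots,t_r)$, the curve is defined over a finite extension of that field.

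\emph{The test class.} By Lemma~\ref{lem:moments} we may assume that all potentials on $G_i$ vanish at $o$. Extend $\alpha_i$, and all flows and potentials on $G_i$, by zero to $G$. Equation \eqref{eq:potential} for $\alpha_i$ remains true. So \S\ref{subsec:forms} gives, for each $i$, a list of $s_i+2$ closed forms
\[
B_i=(\tilde\alpha_i,\eta_{i,0},\dots,\eta_{i,s_i})
\]
on $M(G,\lambda)$. These forms vanish on the section, so they represent normalized lifts of invariant classes in $H^1(\Sigma)=H^1(\overline J)$. Let $I=B_1\sqcup\dots\sqcup B_m$, and let
\[
\omega=\omega_I\in H^{r+2m}(J)
\]
be the product of the normalized lifts of these classes to $J$, as in \S\ref{subsec:pairing}.

We claim that $H^1(L)\cdot\omega=0$. Let $\theta\in\Theta_i$, and let $a_i\in H^1(\Sigma)$ be the restriction of $\tilde\alpha_i$. The form $\theta\wedge\tilde\alpha_i$ is exact by Definition~\ref{def:framework}(a) and \eqref{eq:deta}. Hence $\theta\cdot a_i=0$ in
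\[
H^1(\bT,H^1(\Sigma))=H^1(L,H^1(\overline J))\,.
\]
So the class $\theta\cdot\tilde a_i\in H^2(J)$ comes from $H^2(L)$. It vanishes at the origin of $J$, and is therefore zero. Since $\tilde a_i$ is a factor of $\omega$, and the $\Theta_i$ span $H^1(L)$, the claim follows. By Proposition~\ref{prop:obstruction} we get a linear map
\[
\langle-,\omega\rangle\colon A_m(J)\longrightarrow H^r(L)\,.
\]

\emph{Evaluation.} Let $\bs'=\{s_1',\dots,s_m'\}$. By Lemma~\ref{lem:pontryagin}, the value $\langle C_{\bs'},\omega\rangle$ is a sum over ordered partitions $I=I_1\sqcup\dots\sqcup I_m$ with $|I_j|=s_j'+2$. By Proposition~\ref{prop:transfer}, each factor $\langle C,\omega_{I_j}\rangle$ may be computed on $M(G,\lambda)$.

Consider a partition whose term is nonzero. The $m$ forms $\tilde\alpha_i$ have disjoint supports, so no part contains two of them. Hence each part contains exactly one. The part containing $\tilde\alpha_i$ is contained in $B_i$, because by \eqref{eq:eta} the forms of the other lists vanish on the annuli of $G_i$. This part equals $B_i$, by \eqref{eq:integral} and Lemma~\ref{lem:moments}. So the parts are $B_1,\dots,B_m$ in some order, and $\bs'=\bs$.

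By \eqref{eq:integral} we have $\langle C,\omega_{B_i}\rangle=\pm D_i$. The degree of $D_i$ has the same parity as $|B_i|$, so all orderings of the parts contribute with the same sign. Thus $\langle C_{\bs'},\omega\rangle=0$ for $\bs'\neq\bs$, while $\langle C_\bs,\omega\rangle$ is a nonzero integer multiple of
\[
D_1\wedge\dots\wedge D_m\neq0\,.
\]
Since $A_\bullet(J)$ is graded by dimension, monomials with a different number of factors play no role. The theorem follows.
\end{proof}

\begin{theorem}\label{thm:generic}
Let $C$ be the geometric generic curve of genus $g$ over a field $k$. If $\gamma(\bs)\leq g$, then $C_\bs$ is not a linear combination of the other monomials in $A_\bullet(J)$.
\end{theorem}

\begin{proof}
The groups $A_\bullet$ do not change under extension of algebraically closed fields. We may therefore assume that $k$ is a prime field. Every smooth pointed curve of genus $g$ in the same characteristic is, after a field extension, a specialization of the generic one along a discrete valuation ring. Specialization of cycles preserves algebraic equivalence, and commutes with exterior products and proper pushforward (\cite[\S20.3]{Ful}). So it commutes with $\star$ and with $[n]_*$, and it sends each monomial to the corresponding monomial. A relation for $C$ would then also hold for the curve of Theorem~\ref{thm:main}, which is impossible.
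\end{proof}

\section{Some consequences}\label{sec:consequences}

Fix a point $c\in C$. For a nonempty subset $I\subseteq\{1,\dots,n\}$, let $\Delta_I\subset C^n$ be the curve on which the coordinates in $I$ are equal and all other coordinates are $c$. The \emph{modified diagonal} of $C^n$ is $\sum_I(-1)^{n-|I|}[\Delta_I]$. The \emph{Ceresa cycle} is $[C]-[-1]_*[C]$.

\begin{corollary}\label{cor:applications}
Let $C$ be the geometric generic curve of genus $g$ over any field.
\begin{itemize}
\item[(i)] If $n\geq3$ and $g\geq\gamma(n-2)$, then the modified diagonal is nonzero in $A_1(C^n)$.
\item[(ii)] If $g\geq3m$, then $([C]-[-1]_*[C])^{\star m}$ is nonzero in $A_m(J)$.
\item[(iii)] If $s\geq2$ and $g\geq\gamma(s)$, then the cycle $C_{(s)}$ is nonzero in $A_1(J)$. It is homologically trivial, and its Abel--Jacobi invariant in $H^1(K,H^{2g-3}(\overline J,\bQ_\ell(g-1)))$ is zero for any field of definition $K$ of $(C,c)$ and any $\ell$ invertible in $K$.
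\end{itemize}
\end{corollary}

\begin{proof}
(i) The sum map $C^n\to J$ sends the modified diagonal to
\[
\sum_{j=1}^n(-1)^{n-j}\binom nj[j]_*[C]\,.
\]
The coefficient of $C_{(n-2)}$ in this class is $\sum_j(-1)^{n-j}\binom nj j^n=n!$. Now apply Theorem~\ref{thm:generic}.

(ii) The Ceresa cycle equals $2\sum_{s\text{ odd}}C_{(s)}$. So $C_{(1)}^{\star m}$ has coefficient $2^m$ in its $m$-th power. Apply Theorem~\ref{thm:generic} with $\bs=\{1,\dots,1\}$, for which $\gamma(\bs)=3m$.

(iii) The first assertion is Theorem~\ref{thm:generic}. The map $[2]_*$ acts by $2^{s+2}$ on $C_{(s)}$, by $2^2$ on $H^{2g-2}(\overline J)$, and by $2^3$ on $H^{2g-3}(\overline J)$. Since $s\geq 2$, both invariants vanish.
\end{proof}

The same arguments apply to the curves of Theorem~\ref{thm:main}. For instance, there is a Jacobian over a finite extension of $\bQ(t_1,t_2)$, and one over a finite extension of $\bF_p(t,t_1,t_2)$, with a $1$-cycle that has zero $\ell$-adic Abel--Jacobi invariant and infinite order in the Griffiths group.

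\end{document}
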